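\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\dq}{\overline{\partial}}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\Reg}{Reg}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}

\title{The Levi problem on singular Stein threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32C55, 32E10, 32E40, 32W05}
\keywords{Levi problem, union problem, singular Stein spaces, $L^2$-theory, cusp singularities.}

\begin{document}

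\begin{abstract}
We construct a normal Stein space $X$ of dimension three and a domain $D\subset\subset X$ which is locally Stein, is an increasing union of Stein open sets, and is not Stein. This disproves the conjecture of Col\c{t}oiu that the singular Levi problem has a positive answer in dimension three, and it answers the union problem in that dimension as well. Together with the theorem of Andreotti and Narasimhan, it shows that the Levi problem holds for all Stein spaces of dimension $n$ if and only if $n\leq 2$. On $D$, the $\dq$-equation for $(3,1)$-forms is solvable in $L^2$, but has infinitely many obstructions in $L^{2,loc}$. The space $X$ is a modification of the product of a line with a Hilbert modular cusp.
\end{abstract}

\maketitle

\section{Introduction}

The classical application of H\"ormander's $L^2$-estimates for the $\dq$-operator is the solution of the Levi problem (see \cite{Hoe}). One first solves the $\dq$-equation in weighted $L^2$-spaces. One then lets the weights grow at the boundary, and so passes from square-integrable forms to locally square-integrable ones. The first step has a satisfactory counterpart on a singular complex space $X$ of pure dimension $n$. By the work of Pardon and Stern \cite{PS} and of Ruppenthal \cite{Ru}, the $\dq$-equation for $(n,q)$-forms is locally solvable in $L^2$ at arbitrary singularities, and the $L^2$-complex $\mathcal{C}^{n,*}$ is a fine resolution of the Grauert--Riemenschneider canonical sheaf $\mathcal{K}_X$. The second step needs a plurisubharmonic exhaustion function. In $\C^n$ it comes from the boundary distance, for which there is no substitute at a singular point.

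This difficulty is the subject of two old questions (see \cite{AN}, \cite{FN} and the survey \cite{Co}). An open subset $D$ of a complex space $X$ is called locally Stein if every point of $X$ has a neighborhood $V$ such that $V\cap D$ is Stein.

\begin{ques}\label{q:levi}{\bf (Levi problem)}
Is every locally Stein open subset of a Stein space Stein?
\end{ques}

\begin{ques}\label{q:union}{\bf (Union problem)}
Is the union of an increasing sequence of Stein open subsets of a Stein space Stein?
\end{ques}

For Stein manifolds, both answers are positive by the theorems of Oka, Behnke--Stein and Docquier--Grauert \cite{DG}. The basic result in the presence of singularities dates from 1964:

\begin{thm}\label{thm:AN}{\bf (Andreotti--Narasimhan \cite{AN})}
A locally Stein open subset of a Stein space with isolated singularities is Stein.
\end{thm}

A reduced space is Stein if and only if its normalization is Stein \cite{Na2}, so this settles Question \ref{q:levi} in dimension at most two. In dimension four, a counterexample was found very recently. Preda \cite{Pr} realized the non-Stein fiber bundle of C{\oe}ur\'e and Loeb \cite{CL} as an open subset of a Stein space, and a realization of this kind leads to:

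\begin{thm}\label{thm:KO}{\bf (Kusakabe--Ohsawa \cite{KO})}
There is a normal Stein threefold $Z'$ with one singular point such that $\C^*\times Z'$ contains a locally Stein open subset which is not Stein.
\end{thm}

Their domain contains a compact set which lies in no Stein open subset of the domain, so it does not bear on Question \ref{q:union}.

This leaves dimension three, where the evidence pointed the other way. Col\c{t}oiu and Diederich \cite{CD} proved that the complement of a hypersurface in a Stein threefold is Stein as soon as it is locally Stein. This result and a theorem of Brun on products of a compact curve with a Stein manifold led to:

\begin{conj}\label{conj:Co}{\bf (Col\c{t}oiu \cite[Conjecture 1]{Co})}
Question \ref{q:levi} has a positive answer for Stein spaces of dimension three.
\end{conj}

Our main result disproves this conjecture. The same domain answers Question \ref{q:union}.

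\begin{thm}\label{thm:A}
There exist a normal Stein space $X$ of dimension three, a function $t\in\OO(X)$, and a connected open set $D\subset\subset X$ contained in $\Reg X$, with the following properties.
\begin{enumerate}
\item[(i)] The sets $D\cap\{t\neq0\}$ and $D\cap\{|t|<1/e\}$ are Stein. In particular, $D$ is locally Stein.
\item[(ii)] $D$ is the union of an increasing sequence of Stein open sets.
\item[(iii)] There is a sequence of closed analytic discs in $D$ whose boundaries lie in a fixed compact subset of $D$, and whose centers leave every compact subset of $D$. In particular, $D$ is not Stein.
\end{enumerate}
\end{thm}

Taking products with $\C^{n-3}$ and using Theorem \ref{thm:AN}, we obtain:

\begin{cor}\label{cor:threshold}
Question \ref{q:levi} has a positive answer for all reduced Stein spaces of dimension $n$ if and only if $n\leq2$. Question \ref{q:union} has a negative answer in every dimension $n\geq3$.
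\end{cor}

The example separates the two steps of H\"ormander's method. As in \cite{Ru}, let $H^{p,q}_{max}$ denote the cohomology of the $\dq$-operator in the sense of distributions on square-integrable forms, with respect to a Hermitian metric on $X$.

\begin{thm}\label{thm:B}
For the domain $D$ of Theorem \ref{thm:A}, we have $H^{3,q}_{max}(D)=0$ for all $q>0$, whereas
\[
H^1\big(\Gamma(D,\mathcal{C}^{3,*})\big)\cong H^1(D,\mathcal{K}_X)
\]
has infinite dimension.
\end{thm}

Let us describe the construction. We start from a cusp singularity $(Z,o)$, and obtain $X$ from $\C\times Z$ by a modification over $\{t=0\}$. A punctured neighborhood of $o$ contains a Stein strip which spirals into $o$. In $Z$ there are monomial discs through $o$ whose boundaries stay in a fixed compact part of the strip, and which follow the spiral for as many turns as we like. We lift such a disc to $X$ by taking for $t$ a polynomial whose zeros are chosen among the points where the disc crosses two fixed curves in $Z$. At two of these zeros the modification prescribes the derivative of $t$, and this makes the lifted disc rigid.

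The key point is the choice of the zeros. By an expansion in powers of a quadratic unit, we can arrange that the boundary of the rigid disc lies in a fixed compact set, while the degree of $t$ is a very small power of the conformal length of the disc. The small degree allows us to enclose the disc in a pseudoconvex tube which is extremely thin over most of its length. The domain is the union of a sparse sequence of such tubes with a part of the product of the strip and a punctured disc. The rigid discs need the region $|t|\approx1$ for their boundaries, and so they do not obstruct Steinness over $\{|t|<1/e\}$.

The idea of making discs rigid by blowing up, in order to obtain non-Stein increasing unions, goes back to Forn{\ae}ss \cite{Fo}. Cusp singularities also underlie the example of C{\oe}ur\'e and Loeb, as was shown by Zaffran \cite{Za}. We do not use that example or Theorem \ref{thm:KO}. Our space has non-isolated singularities, and we say nothing about Question \ref{q:union} for surfaces or for threefolds with isolated singularities.

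Section \ref{sec:prelim} contains preliminaries and the definition of $X$. The discs are constructed in Section \ref{sec:discs} and their tubes in Section \ref{sec:tubes}. In Section \ref{sec:domain} we assemble the domain and embed it into $X$, and Section \ref{sec:proofs} contains the proofs of Theorems \ref{thm:A} and \ref{thm:B}. The arithmetic is done in an appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Stein open sets}
We use the following standard results.
\begin{enumerate}
\item[(S1)] A locally Stein open subset of a Stein manifold is Stein \cite{DG}.
\item[(S2)] A relatively compact, locally Stein open subset of a complex manifold which carries a continuous strictly plurisubharmonic function is Stein \cite{El}.
\item[(S3)] If $\psi$ is plurisubharmonic on a Stein manifold, then $\{\psi<c\}$ is Stein, and it is Runge if $\psi$ is continuous. An increasing union of Stein manifolds, each of which is Runge in the next, is Stein (see \cite{Hoe}, \cite{St}).
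\item[(S4)] A holomorphic map with discrete fibers from an $n$-dimensional manifold to a normal space of pure dimension $n$ is open. If it is injective, it is biholomorphic onto its image (see \cite{GR}).
\end{enumerate}
By (S3), an open subset of a manifold which is given near each point by finitely many inequalities $\psi<0$, with $\psi$ plurisubharmonic, is locally Stein. Note also that a finite disjoint union of locally Stein open sets is locally Stein.

\subsection{A cusp singularity}
Let $\lambda=2+\sqrt3$, so that $\lambda+\lambda^{-1}=4$, and put
\[
T=\big\{z=(z_j)_{j\in\Z}\in(\C^*)^\Z:\ z_{j-1}z_{j+1}=z_j^4\ \text{ for all } j\big\}.
\]
Any two consecutive coordinates identify $T$ with $(\C^*)^2$. There are unique real functions $y,y'$ on $T$ with
\begin{equation}\label{eq:yy}
-\log|z_j|=y\lambda^{-j}+y'\lambda^{j}\qquad(j\in\Z).
\end{equation}
They are linear in $\log|z_0|$ and $\log|z_1|$, hence pluriharmonic. The shift $(\gamma z)_j=z_{j+1}$ sends $(y,y')$ to $(y/\lambda,\lambda y')$, and acts freely and properly on the Stein manifold $T^+=\{y>0,\ y'>0\}$. On $T^+$, the sequence \eqref{eq:yy} is strictly convex in $j$, and its minimum
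\[
\mu(z)=\min_j\big(-\log|z_j|\big)\geq2\sqrt{yy'}
\]
is invariant under $\gamma$.

The quotient $Z^*=T^+/\gamma$ is a Hilbert modular cusp for the field $\mathbb{Q}(\sqrt3)$. By \cite[\S2]{Hi}, adding one point $o$, with the sets $\{yy'>c\}\cup\{o\}$ as a basis of neighborhoods, gives a normal complex surface $Z$. The function $1/(yy')$ is a continuous exhaustion of $Z$, strictly plurisubharmonic outside $o$. So $Z$ is $1$-convex and has no compact curves, and is therefore Stein \cite{Na1}.

For an integer $\kappa\geq1$, consider the product
\begin{equation}\label{eq:theta}
\Theta_\kappa(z)=z_i^\kappa\prod_{j\geq i}\Big(1+\Big(\frac{z_{j+1}}{z_j}\Big)^\kappa\Big)\prod_{j\leq i}\Big(1+\Big(\frac{z_{j-1}}{z_j}\Big)^\kappa\Big).
\end{equation}
(Such functions are known as local Borcherds products, see \cite{Br}.) It converges locally uniformly on $T^+$. It does not depend on $i$, because $z_i^\kappa(1+(z_{i+1}/z_i)^\kappa)$ is symmetric in $z_i$ and $z_{i+1}$. Hence it is invariant under $\gamma$, and by normality it defines a holomorphic function on $Z$. We put
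\[
f=\Theta_8,\qquad g=\Theta_1,\qquad G=g^8-f.
\]
At a point of $T^+$, at most one of the ratios $z_{j+1}/z_j$ has modulus one. So $f$ and $g$ have no common zero in $Z^*$, and $G\neq0$ at each point of $Z^*$ where $fg=0$.

\subsection{The threefold $X$}
Let $t$ be the coordinate of $\C$. On $\C^*\times Z$ we define
\begin{equation}\label{eq:F}
F_1=\frac{fgG}{t},\qquad F_2=\frac{fg^{10}}{t},\qquad F_3=\frac{f^2G^3(g-19t)}{t^2}.
\end{equation}
The closure of the graph of $(F_1,F_2,F_3)$ in $\C\times Z\times\C^3$ is an irreducible analytic subset of dimension three. Let $X$ be its normalization. This is a normal Stein threefold, and its open subset $\{t\neq0\}$ is $\C^*\times Z$.

We shall work on the Stein manifold $\T=\C^*\times T^+$, with the covering map
\[
\Pi:\T\longrightarrow\C^*\times Z^*\subset X
\]
and the pluriharmonic function $x=-\log|t|$. We set $x=+\infty$ where $t=0$.

\section{Rigid discs}\label{sec:discs}

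In this section and the next, $n$ is a large integer, and
\[
k=400n,\qquad m=3n,\qquad H=\lambda^k,\qquad S=H^{0.8}.
\]
The symbols $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ and are uniform on the sets under consideration. We call a quantity \emph{negligible} if it is $O(\exp(-cH^{0.95}))$ for some $c>0$. It remains so after multiplication by a fixed power of $H$ or of $e^{S}$.

\subsection{Coordinates}
For $j\in\Z$ and $l\geq0$, put
\[
c_j=\frac{\lambda^j+\lambda^{-j}}2,\qquad q_l=c_{l+1}-c_l,\qquad \sigma_l=\frac{2}{\lambda^{2l+1}-1},\qquad \eta_l=c_l\sigma_l+\lambda^{-l}.
\]
The $c_j$ are integers, $(c_0,c_1,c_2,c_3)=(1,2,7,26)$, the $q_l$ are odd, and $q_2=19$. We have $\sigma_0<1$, $\sigma_{l+1}\leq\sigma_l/2$, and
\begin{equation}\label{eq:qsigma}
q_l\sigma_l=\lambda^{-l}-\lambda^{-l-1}.
\end{equation}

For $0<|\xi|<1$ and $\Re\omega>0$, define $z=z(\xi,\omega)\in T^+$ by
\begin{equation}\label{eq:param}
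z_{k+j}=\xi^{c_j}\exp(-\lambda^j\omega)\qquad(j\in\Z).
\end{equation}
Then $z_k=\xi e^{-\omega}$, and the monomial $u=z_{k+1}/z_k^2$ equals $e^{-\sqrt3\,\omega}$. Every point of $T^+$ with $|u|<1$ is of this form. If $\omega$ is restricted to a disc of radius one, the parametrization is injective. On $T^+$ we introduce the pluriharmonic functions
\begin{equation}\label{eq:sh}
s=2y/H,\qquad h=Hy'-y/H.
\end{equation}
By \eqref{eq:yy}, we have $s=-\log|\xi|$ and $h=\Re\omega$ at the point $z(\xi,\omega)$. As $\xi\to0$, the image of $z(\xi,\omega)$ in $Z$ tends to $o$.

For $j\geq k$, the ratio $z_{j+1}/z_j$ has modulus less than one. The other ratios are
\begin{equation}\label{eq:ratio}
\frac{z_{k-l-1}}{z_{k-l}}=\big(\xi e^{\sigma_l\omega}\big)^{q_l}\qquad(l\geq0),
\end{equation}
by \eqref{eq:qsigma}. So the zeros of $fg$ in the punctured $\xi$-disc are simple and have the form $\xi=\epsilon e^{-\sigma_l\omega}$ with a root of unity $\epsilon$. We call $l$ the \emph{level} of such a zero. At level $l$, the function $f$ has $8q_l$ zeros, and $\xi=-e^{-\sigma_l\omega}$ is a zero of $g$. It also follows from \eqref{eq:qsigma} and \eqref{eq:param} that
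\begin{equation}\label{eq:mu}
\mu=s+\sum_{l\geq0}q_l\min(s,\sigma_lh).
\end{equation}

\subsection{The choice of the zeros}
The next statement is proved in the appendix.

\begin{prop}\label{prop:digits}
For all large $n$ there are integers $0\leq d_l\leq8q_l$, $2\leq l\leq8n$, with $d_2=d_m=1$ and
\[
N:=18+\sum_ld_l\leq H^{0.01},
\]
such that the numbers
\[
\delta_j=18\sigma_j+\sum_ld_l\min(\sigma_j,\sigma_l)-\eta_j\qquad(j=2,m)
\]
satisfy
\[
|\delta_2|\leq2H^{-2},\qquad\Big|\delta_2-\delta_m-\frac{\log(q_m/q_2)}{H}\Big|\leq H^{-2}.
\]
\end{prop}

For each $l\neq2,m$, we choose $d_l$ distinct zeros of $f$ of level $l$. To these we add the two zeros $\alpha_j(\omega)=-e^{-\sigma_j\omega}$, $j=2,m$, of $g$. Let $\mathcal{A}$ be the resulting set of functions of $\omega$, and put
\[
P(\xi,\omega)=\xi^{18}\prod_{\alpha\in\mathcal{A}}\big(\xi-\alpha(\omega)\big).
\]
This is a monic polynomial in $\xi$ of degree $N$. From now on, let $H/2<\Re\omega<2H$. For $l\leq8n$ we have $\sigma_l\geq H^{-0.04}/\lambda$. Hence each $\alpha(\omega)$ is negligible, and so is the quotient of the smaller by the larger of two zeros of different levels. In particular,
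\begin{equation}\label{eq:Pxi}
P(\xi,\omega)/\xi^N-1\quad\text{is negligible for}\quad|\xi|\geq e^{-3S}.
\end{equation}

We look for discs of the form $t=e^rP(\xi,\omega)$, $z=z(\xi,\omega)$, on which the functions \eqref{eq:F} are holomorphic. At the two zeros $\alpha_j$, this requires $g/t=19$.

\begin{lem}\label{lem:rigid}
There are holomorphic functions $R_2(\omega)$ and $R_m(\omega)$ such that $g/P$ takes the value $19e^{R_j(\omega)}$ at $\xi=\alpha_j(\omega)$, and numbers $\omega_0,r_0$ with
\[
R_2(\omega_0)=R_m(\omega_0)=r_0,\qquad\Re\omega_0=H+O(1),\qquad\Re r_0=o(1).
\]
If $|\omega-\omega_0|<1$, $r\in\C$ and $\Delta=|\omega-\omega_0|+|r-r_0|$, then
\begin{equation}\label{eq:Delta}
H^{-2}\Delta\leq\max_{j=2,m}|r-R_j(\omega)|\leq\Delta.
\end{equation}
\end{lem}

\begin{proof}
Let $j\in\{2,m\}$, and use \eqref{eq:theta} with $i=k-j$. Near $\xi=\alpha_j$, the product of all factors other than $z_{k-j}$ and $1+z_{k-j-1}/z_{k-j}$ differs from $1$ by a negligible amount. At $\xi=\alpha_j$ we have $z_{k-j}=\pm e^{-\eta_j\omega}$, and so \eqref{eq:ratio} gives
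\[
\xi\,\partial_\xi g=\pm q_je^{-\eta_j\omega}(1+\text{negligible}).
\]
On the other hand, $\alpha_j$ is the only element of $\mathcal{A}$ of level $j$. For a zero $\alpha$ of level $l\neq j$, the factor $\alpha_j-\alpha$ is a root of unity times $e^{-\min(\sigma_j,\sigma_l)\omega}(1+\text{negligible})$. So there is a root of unity $\epsilon$ such that, at $\xi=\alpha_j$,
\[
\xi\,\partial_\xi P=\epsilon\,e^{-(\delta_j+\eta_j)\omega}(1+\text{negligible}).
\]
Thus we can take
\[
R_j(\omega)=\delta_j\omega+\log(q_j/q_2)+i\vartheta_j+E_j(\omega),
\]
where $\vartheta_j$ is real and $E_j$ is holomorphic and negligible. By the Cauchy estimates, $E_j'$ is negligible too if $\Re\omega=H+O(1)$.

By Proposition \ref{prop:digits}, the affine part of $R_2-R_m$ has slope $\delta_2-\delta_m\geq1/H$, and it vanishes at a point with real part $H+O(1)$. Rouch\'e's theorem gives a zero $\omega_0$ of $R_2-R_m$ next to that point. Then $\Re r_0=\delta_2\Re\omega_0+\Re E_2(\omega_0)=o(1)$. For $|\omega-\omega_0|<1$ we have $|R_j'|\leq1$ and $|R_2(\omega)-R_m(\omega)|\geq|\omega-\omega_0|/(2H)$. These two inequalities imply \eqref{eq:Delta}.
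\end{proof}

\subsection{A chart around the disc}
Let $\wh{U}$ be the set of all $(\xi,\omega,r,v_2,v_m)\in\C^5$ with
\begin{gather*}
|\xi|<e^{2-S},\qquad|\omega-\omega_0|<1,\qquad|r-r_0|<1,\\
r-R_j(\omega)=v_j\big(\xi-\alpha_j(\omega)\big)\qquad(j=2,m).
\end{gather*}
This is a complex manifold of dimension three. Near the divisor $\{\xi=\alpha_j(\omega)\}$ we can use $(\xi,\omega,v_j)$ as coordinates, and away from these two divisors we can use $(\xi,\omega,r)$. On $\wh{U}$ we put $t=e^rP(\xi,\omega)$. The map $(t,z(\xi,\omega))$ is an open embedding of $\wh{U}\cap\{t\neq0\}$ into $\T$, and we identify this set with its image.

\begin{lem}\label{lem:chart}
The map $\Pi$ extends from $\wh{U}\cap\{t\neq0\}$ to a locally biholomorphic map $\wh{U}\to\Reg X$.
\end{lem}

\begin{proof}
The functions $F_i$ are meromorphic on $\wh{U}$. We show that they are holomorphic, and that the map $(t,z,F_1,F_2,F_3):\wh{U}\to\C\times Z\times\C^3$ has discrete fibers. We only have to look at $\{t=0\}$, which is the disjoint union of the divisors $\{\xi=0\}$ and $\{\xi=\alpha(\omega)\}$, $\alpha\in\mathcal{A}$.

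Near $\xi=0$, write $\zeta=z_k=\xi e^{-\omega}$. Then $z_{k\pm1}/z_k=\zeta u^{\pm1}$, and \eqref{eq:theta} gives
\[
g=\zeta+(u+u^{-1})\zeta^2+\dots,\qquad f=\zeta^8+O(\zeta^{16}),\qquad G=8(u+u^{-1})\zeta^9+\dots
\]
Since $t$ vanishes to order exactly $18$, the $F_i$ are holomorphic. On $\{\xi=0\}$ we have $F_1/F_2=8(u+u^{-1})$, and $F_2$ is $e^{-r}$ times a nowhere vanishing function of $\omega$. So the fibers are discrete.

On $\{\xi=\alpha(\omega)\}$, the point of $Z^*$ determines $\omega$ up to a discrete set. If $\alpha$ is a zero of $f$, then $f/t$ is holomorphic along this divisor, and hence so are the $F_i$. On the divisor, $F_1$ is $e^{-r}$ times a nowhere vanishing function of $\omega$.

If $\alpha=\alpha_j$, then $g/t$ is holomorphic along the divisor, and by Lemma \ref{lem:rigid}
\[
\frac gt=19\exp\Big(\big(\xi-\alpha_j(\omega)\big)\big(a(\xi,\omega)-v_j\big)\Big)
\]
with a holomorphic function $a$. So $(g-19t)/t^2$ is holomorphic as well. On the divisor, $F_3$ is a non-constant affine function of $v_j$ for each fixed $\omega$. The fibers are therefore discrete in all cases.

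As $\wh{U}$ is smooth, the map lifts to the normalization $X$. The lift $\Pi$ is open by (S4). Every point of $\wh{U}$ has a neighborhood $W$ such that $\Pi$ is injective on $W\cap\{t\neq0\}$. If $\xi\neq0$ at the point, this holds because $T^+\to Z^*$ is a covering. If $\xi=0$, it holds because $z_k$ is the unique coordinate of maximal modulus nearby. Then $\Pi$ is injective on $W$, since otherwise the images of two disjoint open subsets of $W$ would meet in a non-empty open set, and hence at a point with $t\neq0$. Now use (S4) again.
\end{proof}

Finally, we define the closed disc
\[
\Gamma(\xi)=\big(e^{r_0}P(\xi,\omega_0),\,z(\xi,\omega_0)\big),\qquad|\xi|\leq e^{-4/H}.
\]
For $|\xi|<e^{2-S}$, we regard it as the disc $\{\omega=\omega_0,\ r=r_0,\ v_2=v_m=0\}$ in $\wh{U}$. Its boundary lies in $\{y=2\}$. By \eqref{eq:sh} and \eqref{eq:Pxi},
\begin{equation}\label{eq:ondisc}
x=Ns+o(1),\qquad y'=1+o(1)\qquad\text{on }\Gamma\cap\{s\leq3S\}.
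\end{equation}

\section{Pseudoconvex tubes around the discs}\label{sec:tubes}

\subsection{Two monomials}
For $s\leq3S$, the disc $\Gamma$ is very close to the cylinder on which $u$ and $\tau=t/z_k^N$ take the constant values
\[
u_0=e^{-\sqrt3\,\omega_0},\qquad\tau_0=e^{r_0+N\omega_0}.
\]
The functions $\log|u/u_0|$ and $\log|\tau/\tau_0|$ are of size $H$ or more on compact sets. We need equations of the cylinder which are much smaller there.

Let $p/b$ be a convergent of the continued fraction of $N/\sqrt3$, and let $b'$ be the next denominator. The integer $b^2N^2-3p^2$ is not zero, so
\[
\frac1{3bN}\leq|bN-\sqrt3\,p|\leq\frac{\sqrt3}{b'},
\]
and $b'\leq6Nb$. Since $N\leq H^{0.01}$, there are consecutive convergents $p_1/b_1$ and $p_2/b_2$ with
\[
H^{0.6}\leq b_1<b_2\leq H^{0.65}.
\]
The matrix with rows $(b_i,p_i)$ is unimodular, and its entries are at most $H^{0.7}$. Put
\[
V_i=(\tau/\tau_0)^{b_i}(u/u_0)^{p_i},\qquad\ell_i=\frac1{b_i}\log|V_i|\qquad(i=1,2).
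\]
We have $\log|u|=-\sqrt3\,h$ and $\log|\tau|=-x+N(s+h)$, so that
\[
\ell_i=Ns-x-\Re r_0+\big(N-\sqrt3\,p_i/b_i\big)(h-\Re\omega_0).
\]
Here $|N-\sqrt3\,p_i/b_i|\leq2H^{-1.2}$, and $\Re r_0=O(1/H)$ by the proof of Lemma \ref{lem:rigid}. It follows that
\begin{equation}\label{eq:ell}
|\ell_i-(Ns-x)|\leq H^{-0.1}(1+y'+s)\qquad\text{on }\T.
\end{equation}
On $\wh{U}\cap\{s\leq3S\}$, \eqref{eq:Pxi} shows that
\begin{equation}\label{eq:VU}
V_i=\exp\Big(b_i(r-r_0)+(b_iN-\sqrt3\,p_i)(\omega-\omega_0)+\text{negligible}\Big).
\end{equation}

\subsection{The tube}
Consider the Stein open set
\[
\Sigma=\big\{y>1,\ \ 0.9<y'<3,\ \ -1<x<\sqrt y\,\big\}\subset\T.
\]
Fix a number $A\geq2$, independent of $n$. We define a plurisubharmonic function on $\T$ by
\[
\varphi=\max_{i=1,2}\ \frac1{b_i}\log\Big|1-\frac1{V_i}\Big|+H^{-0.7}\Big(\frac{2x}N-s\Big)-A.
\]
Let $U\subset\wh{U}$ be the open set given by the conditions
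\begin{equation}\label{eq:U}
s>S-1,\qquad\max(|v_2|,|v_m|)<\exp(S-H^{0.1}),\qquad\varphi<0\ \text{ if }s\leq2S.
\end{equation}

\begin{lem}\label{lem:tube}
For large $n$ the following holds.
\begin{enumerate}
\item[(a)] At a point of $\Sigma$ with $x\leq\frac12+\frac14Ns$, we have $\varphi<0$.
\item[(b)] Let $C$ be fixed. On $\Sigma\cap\{y\leq C\}$ we have $\varphi<0$ where $x\leq A-1$, and $\varphi>0$ where $x\geq A+1$.
\item[(c)] $U$ is relatively compact and locally Stein in $\wh{U}$. On $U$ we have $\Re r=o(1)$, $x\geq18s-1$ and $x\geq N(S-1)-1$.
\item[(d)] On $U\cap\{s<2S+1\}$ we have $x=Ns+o(1)$, $y'=1+o(1)$ and $V_1=1+o(1)$. In particular, this set lies in $\Sigma$.
\item[(e)] A point of $\Sigma$ with $|s-S|<1$, $x\geq\frac23Ns$ and $\varphi<0$ belongs to $U$, and satisfies $|1-V_1|\leq\exp(-H^{0.6})$.
\item[(f)] $\Gamma\cap\{s>S-1\}\subset U$ and $\Gamma\cap\{s\leq S\}\subset\Sigma\cap\{\varphi<0\}$.
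\end{enumerate}
\end{lem}

\begin{proof}
The first term of $\varphi$ is at most $\max(0,-\ell_1,-\ell_2)+o(1)$. Under the assumption of (a), we have $-\ell_i\leq1$ by \eqref{eq:ell}, and the second term of $\varphi$ is at most $o(1)$. This proves (a). On $\Sigma\cap\{y\leq C\}$, \eqref{eq:ell} gives $\ell_i=-x+o(1)$. So $\varphi\leq\max(x,0)-A+o(1)$, and $\varphi=x-A+o(1)$ where $x\geq1$. This proves (b).

At a point of $\wh{U}$ which satisfies the first two conditions in \eqref{eq:U}, we obtain from \eqref{eq:Delta} that
\begin{equation}\label{eq:thin}
\Delta\leq H^2\exp(S-H^{0.1})\big(e^{-s}+\text{negligible}\big)\leq\exp(-H^{0.1}/2).
\end{equation}
So $U$ is relatively compact in $\wh{U}$, and $\Re r=o(1)$. The two lower bounds for $x$ follow from $|\xi-\alpha|\leq e^{1-S}+\text{negligible}$. The estimates in (d) follow from \eqref{eq:thin}, \eqref{eq:Pxi}, \eqref{eq:sh} and \eqref{eq:VU}. They imply $x<\sqrt y$, because $Ns=O(H^{0.81})$ and $\sqrt y\geq H^{0.9}/2$ there.

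If in addition $|s-2S|<1$, then \eqref{eq:thin} and \eqref{eq:VU} give $|1-1/V_i|\leq e^{-S/2}$, and hence
\[
\varphi\leq-\tfrac12H^{0.15}+3H^{0.1}<0.
\]
So the third condition in \eqref{eq:U} is redundant near $s=2S$. Thus $U$ is given locally by plurisubharmonic inequalities, and (c) and (d) are proved.

At a point as in (e), the second term of $\varphi$ is at least $\frac14H^{0.1}$. So $\varphi<0$ forces $|1-1/V_i|\leq\exp(-H^{0.65})$ for $i=1,2$. By unimodularity, $u/u_0$ and $\tau/\tau_0$ differ from $1$ by $O(H\exp(-H^{0.65}))$. Using \eqref{eq:Pxi}, we see that the point lies in $\wh{U}$, with $\Delta\leq\exp(-H^{0.6})$. By \eqref{eq:Delta}, $|v_j|\leq2\Delta/|\xi|<\exp(S-H^{0.1})$. This proves (e).

On $\Gamma\cap\{s\leq3S\}$, the quantities $1-1/V_i$ are negligible by \eqref{eq:Pxi}. With \eqref{eq:ondisc} we get $\varphi\leq-cH^{0.3}+4H^{0.1}<0$ for some $c>0$. For $s\leq S$, we have $y\geq2$ and $Ns=2Ny/H=o(\sqrt y)$. Now (f) follows from \eqref{eq:ondisc}.
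\end{proof}

\section{The domain}\label{sec:domain}

\subsection{Definition}
We apply the construction to a rapidly increasing sequence $n_1<n_2<\dots$, and mark the objects belonging to $n_\nu$ by the index $\nu$. We put
\[
Y_0=1,\qquad A_1=2,\qquad Y_\nu=\tfrac12H_\nu S_\nu,\qquad A_{\nu+1}=\tfrac45N_\nu S_\nu.
\]
Thus $y=Y_\nu$ means $s_\nu=S_\nu$. The constant $A_\nu$ is used in the definition of $\varphi_\nu$, and it is known before $n_\nu$ is chosen. For a point of $\Sigma$, consider the condition
\begin{equation}\tag{$C_\nu$}
\varphi_\nu<0\ \text{ if }y\geq Y_{\nu-1},\qquad\text{and}\qquad x<\tfrac23N_\nu s_\nu\ \text{ if }y\geq Y_\nu.
\end{equation}
We take $n_\nu$ so large that Lemma \ref{lem:tube} applies and, if $\nu>1$:
\begin{enumerate}
\item[(I1)] $H_\nu>3H_{\nu-1}^2$.
\item[(I2)] On $\Sigma\cap\{y\leq3H_{\nu-1}^2\}$, we have $\varphi_\nu<0$ where $x\leq A_\nu-1$, and $\varphi_\nu>0$ where $x\geq A_\nu+1$.
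\item[(I3)] Every point of $\Sigma$ with $x\leq\frac12+N_\nu s_\nu$ satisfies $(C_j)$ for all $j<\nu$.
\end{enumerate}
Here (I2) is Lemma \ref{lem:tube}(b). Property (I3) follows from Lemma \ref{lem:tube}(a), because $N_\nu s_\nu=2N_\nu y/H_\nu\leq\frac14N_js_j$ for large $n_\nu$. In Section \ref{ssec:psi} we will add finitely many further requirements that $n_\nu$ be large in terms of $n_1,\dots,n_{\nu-1}$.

On $\wh{U}_\nu\cap\{t\neq0\}$ we have $y>H_\nu$ and, by \eqref{eq:sh},
\begin{equation}\label{eq:yprime}
y'=1+y/H_\nu^2+o(1).
\end{equation}
A common point of $\wh{U}_\nu$ and $\wh{U}_j$ with $j>\nu$ would therefore have $H_j<y\leq2H_\nu^2$, which is excluded by (I1). So these sets are pairwise disjoint in $\T$. We glue all the $\wh{U}_\nu$ to $\T$ along $\{t\neq0\}$, and obtain a complex manifold
\[
\NN=\T\cup\bigcup_\nu\wh{U}_\nu.
\]
It is Hausdorff, because $t$ is continuous on $\NN$ and the $\wh{U}_\nu$ are disjoint. By Lemma \ref{lem:chart}, we have a locally biholomorphic map $\Pi:\NN\to\Reg X$.

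Let $B$ be the set of all points of $\Sigma$ which satisfy $(C_\nu)$ for every $\nu$. It is open, and only finitely many of the conditions matter on each bounded range of $y$. We define
\[
\Omega=B\cup\bigcup_{\nu\geq1}U_\nu,\qquad\Omega_\nu=\big(B\cap\{y<Y_\nu\}\big)\cup\bigcup_{j<\nu}U_j.
\]

\subsection{Pseudoconvexity}

\begin{lem}\label{lem:glue}
We have $B\cap U_\nu=U_\nu\cap\{t\neq0,\ y<Y_\nu\}$, and $\Omega$ is locally Stein in $\NN$.
\end{lem}

\begin{proof}
We omit the index $\nu$ from $s$, $S$, $N$ and $H$. A point of $U_\nu$ with $s<S$ lies in $\Sigma$ and satisfies $(C_j)$ for $j<\nu$, by Lemma \ref{lem:tube}(d) and (I3). It satisfies $(C_\nu)$ by \eqref{eq:U}, and the later conditions are void. So it lies in $B$. A point of $U_\nu\cap\Sigma$ with $y\geq Y_\nu$ has $y\leq3H^2$ by \eqref{eq:yprime}, and $x>A_{\nu+1}+1$ by Lemma \ref{lem:tube}(c). It violates $(C_{\nu+1})$ by (I2). This proves the first assertion.

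Each $U_\nu$ is locally Stein in $\NN$ by Lemma \ref{lem:tube}(c). Let $p\in\NN$. If $t(p)=0$, then $p$ lies in some $\wh{U}_\nu$. As we approach $p$, either $y'\to\infty$, or $y$ stays bounded and $x\to\infty$. So $p$ has a neighborhood which misses $\Sigma$, and in this neighborhood $\Omega=U_\nu$.

Let $p\in\T$, with $y(p)\neq Y_\nu$ for all $\nu\geq1$. Near $p$, the set $\Omega$ is the disjoint union of $B$ and the sets $U_j$ with $Y_j<y(p)$, and $B$ is given by finitely many plurisubharmonic inequalities.

It remains to consider the case $y(p)=Y_\nu$. We work in the region $|s-S|<1$. Let $E$ be the set of points of $\Sigma$ in this region which satisfy $\varphi_\nu<0$ and $(C_j)$ for all $j<\nu$. It is given by finitely many plurisubharmonic inequalities. We claim that $E$ is the part of $B\cup U_\nu$ in the region. It contains that part, by Lemma \ref{lem:tube}(d) and (I3). Conversely, a point of $E$ with $x\geq\frac23Ns$ lies in $U_\nu$ by Lemma \ref{lem:tube}(e). A point of $E$ with $x<\frac23Ns$ has $x\leq A_{\nu+1}-1$, so it satisfies $(C_{\nu+1})$ by (I2) and lies in $B$. This proves the claim. Near $p$, the set $\Omega$ is thus the disjoint union of $E$ and the sets $U_j$, $j<\nu$.
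\end{proof}

\begin{lem}\label{lem:stein}
The sets $\Omega\cap\{t\neq0\}$ and $\Omega_\nu$ are Stein, and $\Omega$ is the increasing union of the $\Omega_\nu$.
\end{lem}

\begin{proof}
The first set is locally Stein in $\T$, so (S1) applies. The set $\Omega_\nu$ is relatively compact in $\NN$. It agrees with $\Omega$ in $\T\cap\{y<Y_\nu\}$, and it agrees with $\Omega$ or is empty near each point with $t=0$. In $\T\cap\{y>Y_{\nu-1}\}$, the set $\Omega$ is the disjoint union of $U_1,\dots,U_{\nu-1}$ and one further open set, and $\Omega_\nu$ arises by intersecting the latter with $\{y<Y_\nu\}$. So $\Omega_\nu$ is locally Stein in $\NN$. A smooth strictly plurisubharmonic function on $X$ pulls back under $\Pi$ to such a function on $\NN$. Hence $\Omega_\nu$ is Stein by (S2). The last assertion is clear.
\end{proof}

\subsection{The embedding into $X$}

\begin{lem}\label{lem:embed}
The map $\Pi$ is injective on $\Omega$. Hence it identifies $\Omega$ with an open subset of $\Reg X$.
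\end{lem}

\begin{proof}
Since $\Pi$ is open, it suffices to prove injectivity on $\Omega\cap\{t\neq0\}$, as in the proof of Lemma \ref{lem:chart}. Suppose that $(t,z)$ and $(t,\gamma^az)$ lie in $\Omega$, with $a\neq0$. As $3/0.9<\lambda$, they cannot both satisfy $0.9<y'<3$. By \eqref{eq:yprime}, one of them lies in some $U_\nu$ and has $y'\geq3$. At that point $s\geq3h$, in the coordinates of $U_\nu$. So $z_k$ is the coordinate of maximal modulus, and $\mu=s+h\leq\frac43s$. Using $x\geq18s-1$, the relation \eqref{eq:ratio} with $l=0$, and the convexity of \eqref{eq:yy}, we obtain
\begin{equation}\label{eq:star}
x>13\mu,\qquad\big|\log|z_{j+1}/z_j|\big|\geq\mu/2\quad\text{for all }j\in\Z.
\end{equation}
This property is invariant under $\gamma$, so both points have it.

Consider any point of $\Omega\cap\{t\neq0\}$ with the property \eqref{eq:star}. It is not in $\Sigma$, where $x<\sqrt y<\mu$. So it lies in some $U_\nu$, whose coordinates we now use. We claim that $s>\sigma_0h$. If not, \eqref{eq:mu} gives
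\[
\mu=2s+\sum_{l\geq1}q_l\min(s,\sigma_lh).
\]
By \eqref{eq:ratio} and \eqref{eq:star}, $q_l|s-\sigma_lh|\geq\mu/2>S-1$. For $l\leq8n$ we have $q_l\leq H^{0.03}$, and hence $|s-\sigma_lh|\geq1$. Thus $|\xi-\alpha|\geq\frac12\max(|\xi|,|\alpha|)$ for all $\alpha\in\mathcal{A}$. Since $d_l\leq8q_l$, we get
\[
x\leq18s+\sum_ld_l\min(s,\sigma_lh)+N+1\leq9\mu+N+1\leq10\mu.
\]
This contradicts \eqref{eq:star} and proves the claim.

So at such a point, $z_{k_\nu}$ is the unique coordinate of maximal modulus, and
\[
-\log\big|z_{k_\nu+1}/z_{k_\nu}^2\big|=\sqrt3\,h=\sqrt3\,H_\nu+O(1).
\]
The left-hand side can be read off from the $\gamma$-orbit of $z$, and it determines $\nu$. Hence our two points lie in the same $U_\nu$, and their maximal coordinates have the same index. This forces $a=0$, a contradiction.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Steinness over a small disc}\label{ssec:psi}
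For a subset $W$ of $\NN$, write $W'=W\cap\{|t|<1/e\}=W\cap\{x>1\}$.

\begin{prop}\label{prop:psi}
If the sequence $(n_\nu)$ increases rapidly enough, there is a continuous plurisubharmonic function $\Psi$ on $\Omega'$ such that $\{\Psi<\nu-1\}\subset\Omega_\nu$ for all $\nu$. Consequently, $\Omega'$ is Stein.
\end{prop}

\begin{proof}
Put $W_\nu=B\cup U_1\cup\dots\cup U_\nu$. Starting from $\Psi_0=1$, we construct continuous plurisubharmonic functions $\Psi_\nu$ on $W_\nu'$ such that
\begin{enumerate}
\item[(1)] $|\Psi_\nu-\Psi_{\nu-1}|\leq2^{-\nu}$ on $\Omega'_{\nu-1}\cup U_1\cup\dots\cup U_{\nu-1}$, if $\nu>1$,
\item[(2)] $\Psi_\nu\geq\min(\Psi_{\nu-1}-2^{-\nu},\nu)$ on $W'_{\nu-1}$,
\item[(3)] $\Psi_\nu\geq\nu$ on $W'_\nu\setminus\Omega_\nu$,
\item[(4)] $\Psi_\nu\leq M_\nu y$ on $B'$, where $M_\nu$ depends only on $n_1,\dots,n_\nu$.
\end{enumerate}
By (2) and (3), all $\Psi_\nu$ are positive. Suppose that $\Psi_{\nu-1}$ is given. We omit the index $\nu$ from $H$, $S$, $N$, $s$ and $b_1$, and write $V$ for the monomial $V_1$ belonging to $n_\nu$. Put
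\[
\psi=\Psi_{\nu-1}+H^2\log|1-V|,\qquad\chi=\log|V|+H^{0.5}-s/S.
\]
On $W'_{\nu-1}$ we define $\Psi_\nu=\max(\psi,\chi)$.

We first examine this function on the set in (1). Its points with $t\neq0$ satisfy $y+y'\leq Cx$, where $C$ depends only on $n_1,\dots,n_{\nu-1}$. Indeed, $x>1$ and $y,y'$ are bounded on $\Sigma'\cap\{y<Y_{\nu-1}\}$, and on the earlier tubes we use \eqref{eq:sh} and Lemma \ref{lem:tube}(c). If $n_\nu$ is large, \eqref{eq:ell} therefore gives $\ell_1\leq-x/2$, that is,
\[
|V|\leq|t|^{b_1/2}\leq\exp(-H^{0.6}/2).
\]
So $V$ extends holomorphically across $\{t=0\}$ in the earlier tubes, and $\chi<-1<\psi$ on the set in (1). Hence $\Psi_\nu=\psi$ there. This proves (1), and shows that $\Psi_\nu$ is continuous and plurisubharmonic on $W'_{\nu-1}$.

On $B'\cap\{y\geq Y_\nu\}$ we have $x<\frac23Ns$ by $(C_\nu)$. So $\ell_1\geq s$ by \eqref{eq:ell}, and $\chi\geq H^{0.5}\geq\nu$. At a point of $B'$ with $y<Y_\nu$, there are two cases. If $\log|V|\geq-H^{0.4}$, then $\chi\geq H^{0.5}-H^{0.4}-1\geq\nu$. Otherwise $\psi\geq\Psi_{\nu-1}-2^{-\nu}$. This proves (2), and (3) on $B'$. Property (4) holds because $\log|V|$ is bounded above by a multiple of $y$ on $\Sigma'$.

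It remains to extend $\Psi_\nu$ to $U_\nu$. By Lemma \ref{lem:glue}, $U_\nu$ meets $W_{\nu-1}$ in $U_\nu\cap\{s<S\}$. There, (4) and Lemma \ref{lem:tube}(d),(e) give
\[
\psi\leq M_{\nu-1}H^{1.8}-H^{2.6}<0,\qquad\chi=H^{0.5}-1+o(1).
\]
On $U_\nu\cap\{|s-2S|<1\}$ we have $\chi=H^{0.5}-2+o(1)$. So we obtain a continuous plurisubharmonic extension by setting, on $U_\nu$,
\[
\Psi_\nu=\max\big(\chi,\,H^{0.5}-\tfrac32\big)\ \text{ for }s<2S,\qquad\Psi_\nu=H^{0.5}-\tfrac32\ \text{ for }s\geq2S.
\]
It satisfies (3), and the construction is complete.

By (1), the $\Psi_j$ converge uniformly on each $\Omega'_\nu$. The limit $\Psi$ is continuous and plurisubharmonic on $\Omega'$. A point of $\Omega'\setminus\Omega_\nu$ lies in $W'_j\setminus\Omega_j$ for some $j\geq\nu$. By (3) and (2), we have $\Psi\geq j-1\geq\nu-1$ at this point.

Thus $\{\Psi<\nu-1\}$ is a sublevel set of $\Psi$ in the Stein manifold $\Omega'_{\nu+1}$, and so is $\{\Psi<\nu\}$. By (S3), both are Stein, the first is Runge in the second, and their union $\Omega'$ is Stein.
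\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
We regard $\Omega$ as an open subset of $X$, by Lemma \ref{lem:embed}. It has the properties (i) and (ii) by Lemma \ref{lem:stein} and Proposition \ref{prop:psi}. The set
\[
K=\big\{(t,z)\in\T:\ y=2,\ \ 0.95\leq y'\leq2,\ \ |x|\leq\tfrac12\big\}
\]
is compact and connected, and it lies in $B$ by Lemma \ref{lem:tube}(a). The disc $\Gamma_\nu$ lies in $B\cup U_\nu$, by Lemma \ref{lem:tube}(f), \eqref{eq:ondisc} and (I3). On its boundary we have $y=2$ and $N_\nu s_\nu=o(1)$, so the boundary lies in $K$ by \eqref{eq:ondisc}. Its center is a point of $U_\nu$ with $t=0$, and hence does not belong to $\Omega_j$ for $j\leq\nu$. Every compact subset of $\Omega$ lies in some $\Omega_j$. So $\Omega$ has property (iii).

Let $\rho$ be a smooth strictly plurisubharmonic exhaustion function of $X$, and let $c>\max_K\rho$. Define $D$ to be the connected component of $\Omega\cap\{\rho<c\}$ which contains $K$. It is relatively compact in $X$. It contains all the discs $\Gamma_\nu$ by the maximum principle, so it satisfies (iii). By (S3), its intersection with any Stein open subset of $\Omega$ is Stein. So it satisfies (i) and (ii). Finally, (iii) shows that the holomorphic hull of $K$ in $D$ is not compact. \qed

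\subsection{Proof of Theorem \ref{thm:B}}
All Hermitian metrics on $X$ are equivalent on $D$, so we may use $i\partial\dq\rho$. Let $\phi$ be a square-integrable $\dq$-closed $(3,q)$-form on $D$, with $q>0$. On each of the Stein manifolds $D\cap\Omega_\nu$, the estimate of H\"ormander and Demailly \cite[Th\'eor\`eme 4.1]{De} with the weight $e^{-\rho}$ gives a solution of $\dq\beta_\nu=\phi$ whose weighted norm is at most that of $\phi$. The weight is bounded above and below on $D$. So a weak limit of the $\beta_\nu$ is a square-integrable solution on $D$, and $H^{3,q}_{max}(D)=0$.

The isomorphism in the statement is the Dolbeault isomorphism, since $D\subset\Reg X$. The smooth surface $D_0=D\cap\{t=1/4\}$ is Stein by Theorem \ref{thm:A}(i). Multiplication by $t-1/4$ shows that the cokernel of the restriction map
\begin{equation}\label{eq:restr}
H^0(D,\mathcal{K}_X)\longrightarrow H^0(D_0,\mathcal{K}_X|_{D_0})
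\end{equation}
injects into $H^1(D,\mathcal{K}_X)$.

On $\Gamma_\nu$, the function $t$ vanishes at the center and satisfies $|t|\geq e^{-1/2}$ on the boundary. So $\Gamma_\nu$ meets $D_0$ at a point $a_\nu$. For fixed $j$, we have $x\to0$ on $\Gamma_\nu\cap\Omega_j$ as $\nu\to\infty$, by \eqref{eq:ondisc}. Hence the $a_\nu$ leave every compact subset of $D$, and after passing to a subsequence they are distinct. As $D_0$ is Stein, sections of $\mathcal{K}_X|_{D_0}$ take arbitrary values at these points. On the other hand, we can trivialize $\mathcal{K}_X$ over each disc and apply the maximum principle. This gives constants $L_\nu>0$ with $|\phi(a_\nu)|\leq L_\nu\max_K|\phi|$ for all $\phi\in H^0(D,\mathcal{K}_X)$. The sequences of size $O(L_\nu)$ have infinite codimension in the space of all sequences. So the cokernel of \eqref{eq:restr} has infinite dimension. \qed

\section{Appendix -- Proof of Proposition \ref{prop:digits}}

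A greedy expansion in the numbers $\sigma_l$, $l\leq n$, has an error of order $\lambda^{-2n}$. We need a much smaller error, and obtain it from the fact that $\sigma_l$ is not exactly a geometric sequence.

\begin{lem}\label{lem:fine}
For every integer $R\geq1$ there is an integer $C$ with the following property. If $n$ is large and $\beta$ is real with $|\beta|\leq2\sigma_{n-1}$, then there are integers $e_n,\dots,e_{2n}$ with
\[
|e_l|\leq C,\qquad\sum_le_l=0,\qquad\Big|\beta-\sum_le_l\sigma_l\Big|\leq\lambda^{-Rn}.
\]
\end{lem}

\begin{proof}
For $1\leq r\leq R$, the polynomial
\[
Q_r(w)=(w-1)\prod_{a=1}^{r-1}(w-\lambda^{2a})(w-\lambda^{-2a})=\sum_{i=0}^{2r-1}Q_{r,i}\,w^i
\]
has integer coefficients whose sum is zero. Since $\sigma_l=2\sum_{a\geq1}\lambda^{-a(2l+1)}$, we have
\[
\beta_{r,l}:=\sum_iQ_{r,i}\,\sigma_{l+i}=2\sum_{a\geq r}Q_r(\lambda^{-2a})\,\lambda^{-a(2l+1)}.
\]
As $Q_r(\lambda^{-2r})\neq0$, the number $|\beta_{r,l}|$ is comparable to $\lambda^{-2rl}$ for large $l$, with constants depending only on $R$.

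Let $1\leq r\leq R$ and $n\leq l\leq2n-2R$. The products $rl$ range from $n$ to $R(2n-2R)$, with gaps of at most $2R^2$. Order the $\beta_{r,l}$ by decreasing modulus. Then the ratios of consecutive moduli are bounded, the first modulus is comparable to $\sigma_{n-1}$, and the last is at most $\lambda^{-Rn}$. Successive division with remainder writes $\beta$, up to an error of at most $\lambda^{-Rn}$, as a combination of the $\beta_{r,l}$ with bounded integer coefficients. Each $\sigma_j$ occurs in at most $2R^2$ of the $\beta_{r,l}$, and the lemma follows.
\end{proof}

We use the lemma with $R=800$, so that $\lambda^{-Rn}=H^{-2}$, and we let $C$ be the corresponding constant. For $i\geq2$, the definitions and \eqref{eq:qsigma} give
\begin{equation}\label{eq:numerics}
\lambda^{-i}\leq\eta_i\leq\tfrac32\lambda^{-i}\leq8q_{i+1}\sigma_{i+1},\qquad\sigma_i\leq15\sigma_{i+1}.
\end{equation}
Hence the greedy algorithm has the following outcome. Let $2\leq i<j-1$ with $j$ large, and let
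\begin{equation}\label{eq:range}
C\sum_{l=j}^{2j}\sigma_l\leq\beta\leq\tfrac32\lambda^{-i}.
\end{equation}
Then there are integers $d_l\geq0$, $i<l\leq2j$, with $d_{i+1}\leq8q_{i+1}$, with $d_l\leq15$ for $i+1<l<j$, with $d_l=C$ for $j\leq l\leq2j$, and with
\begin{equation}\label{eq:greedy}
0\leq\beta-\sum_{i<l\leq2j}d_l\sigma_l<\sigma_{j-1}.
\end{equation}

Put $d_2=d_m=1$ and $L=\log(q_m/q_2)$, so that $L=O(n)$. The number
\[
\theta=\eta_2-19\sigma_2=\lambda^{-2}-12\sigma_2=0.038\dots
\]
is positive, and the definition of the $\delta_j$ gives
\begin{align}
\delta_2-\delta_m&=\sum_{2<l<m}d_l\sigma_l-\theta+\eta_m-\Big(18+\sum_{l<m}d_l\Big)\sigma_m,\label{eq:d1}\\
\delta_m&=\sum_{l>m}d_l\sigma_l-\eta_m+\Big(18+\sum_{l\leq m}d_l\Big)\sigma_m.\label{eq:d2}
\end{align}

We first choose the $d_l$ with $l<m=3n$. Apply \eqref{eq:greedy} with $i=2$, $j=n$ and $\beta=\theta$, and put $d_l=0$ for $2n<l<m$. Then $\sum_{l<m}d_l=O(n)$, and the last two terms of \eqref{eq:d1} are $O(\lambda^{-3n})$. So $|\delta_2-\delta_m-L/H|\leq2\sigma_{n-1}$. Now replace $d_l$ by $d_l+e_l$ for $n\leq l\leq2n$, with $e_l$ from Lemma \ref{lem:fine}. As $\sum e_l=0$, this changes \eqref{eq:d1} by exactly $\sum e_l\sigma_l$. So we can achieve
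\[
|\delta_2-\delta_m-L/H|\leq H^{-2}.
\]

The $d_l$ with $l>m$ do not occur in \eqref{eq:d1}. The number
\[
\beta=\eta_m-\Big(18+\sum_{l\leq m}d_l\Big)\sigma_m-L/H
\]
lies between $\frac12\lambda^{-m}$ and $\frac32\lambda^{-m}$, by \eqref{eq:numerics}. So it satisfies \eqref{eq:range} with $i=m$ and $j=4n$. Apply \eqref{eq:greedy}, and then correct the $d_l$ with $4n\leq l\leq8n$ by Lemma \ref{lem:fine}, with $4n$ in place of $n$. By \eqref{eq:d2}, this gives $|\delta_m+L/H|\leq H^{-2}$, and hence $|\delta_2|\leq2H^{-2}$.

The corrected digits lie between $0$ and $2C$, so $0\leq d_l\leq8q_l$ for all $l$ if $n$ is large. All the $d_l$ except $d_{m+1}$ are bounded. Therefore $N\leq8q_{m+1}+O(n)=O(\lambda^{3n})$, which is less than $H^{0.01}=\lambda^{4n}$ for large $n$. \qed

\end{document}
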